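\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ll}{\mathcal L}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mb}{\mathbf}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{The stationary density profile of TASEP with a slow bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
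We determine how the maximal-current stationary state of the totally asymmetric simple exclusion process with one slow bond approaches its bulk density $\rho$. Simulations had suggested a correction of order $x^{-1}$ (Janowsky and Lebowitz) or $x^{-1/2}$ (Ha, Timonen and den Nijs) at distance $x$ from the bond. We prove that, for every rate $r\in(0,1)$ of the bond, the density is $\rho+(A+o(1))x^{-2/3}$. The amplitude $A$ is expressed through the mean and variance of the current and a universal function defined by the KPZ fixed point. It is negative for $r\le 1/6$ and nonzero for all $r$ outside a discrete, possibly empty, set. We also find the decay of the nearest-neighbor covariance and the scaling limit of the stationary measure far from the bond. The pointwise asymptotics rest on a smoothness estimate for expected last-passage times that does not require the law of the boundary data to be explicit.
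\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Driven lattice gases with a defect}
In a system that transports a conserved quantity, a local obstruction can be felt arbitrarily far away. The basic model of such a bottleneck was introduced by Janowsky and Lebowitz \cite{JL1,JL2}. It is the totally asymmetric simple exclusion process (TASEP) on $\Z$ with a \emph{slow bond}. Each site $x$ holds $\eta_x\in\{0,1\}$ particles. A particle at $x\ne0$ jumps to $x+1$ at rate $1$ when that site is vacant, and a particle at $0$ does so at rate $r\in(0,1)$. No explicit description of the current-carrying stationary measures is known.

For two decades the main question was whether every $r<1$ lowers the maximal current below $1/4$; see \cite{Lig,Sep,CLST}. Basu, Sidoravicius and Sly \cite{BSiS} proved that it does. Start from the step configuration, in which exactly the sites $x\le0$ are occupied, and let $T_n$ be the time at which the $n$th particle crosses the slow bond. Then $n/T_n\to J=J(r)<1/4$. Define $\rho<1/2$ by
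\[
\rho(1-\rho)=J.
\]
Basu, Sarkar and Sly \cite[Theorem 1]{BSaS} proved that the law of this process converges to a stationary measure $\mu$. They also showed that $\mu$ approaches the Bernoulli product measures of densities $\rho$ at $+\infty$ and $1-\rho$ at $-\infty$, as conjectured in \cite[p.~307]{Lig}.

\subsection{The density profile}
Simulations show that the bulk density is approached slowly, with a correction of order $x^{-\nu}$ at distance $x$ from the bond. They disagree about $\nu$. Janowsky and Lebowitz \cite{JL1}, working on a ring, proposed $\nu=1$. Ha, Timonen and den Nijs \cite{HTN}, working on an interval, found $\nu=1/2$ whenever they observed a macroscopic queue, and supported this value by a heuristic argument. They considered $\nu=2/3$ only for a fast bond, $r>1$. To our knowledge, the strongest rigorous statement about the profile is the convergence $\mu(\eta_x)\to\rho$ from \cite{BSaS}, and exponential convergence had not been ruled out for any $r$. We determine the exponent and the amplitude for the infinite-volume measure $\mu$.

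\subsection{The KPZ fixed point with Brownian initial data}
The answer involves the universal limits of the Kardar--Parisi--Zhang (KPZ) class. Let $\Ll$ be the directed landscape \cite{DOV}, so that $y\mapsto\Ll(y,0;0,1)+y^2$ is the Airy$_2$ process. Let $B$ be an independent two-sided standard Brownian motion. For $\sigma\ge0$, put
\begin{equation}\label{hM}
\hh_\sigma(y)=\sup_{y'\in\R}\bigl\{\sqrt2\,\sigma B(y')+\Ll(y',0;y,1)\bigr\},\qquad M(\sigma)=\E\,\hh_\sigma(0).
\end{equation}
This is the KPZ fixed point \cite{MQR} at time $1$, started from Brownian data. The laws of $\hh_\sigma(0)$ were studied by Chhita, Ferrari and Spohn \cite{CFS}. The equilibrium value is $\sigma=1$. In that case $\hh_1(0)$ has the Baik--Rains distribution, which has mean zero \cite{BR,CFS}.

\subsection{Our contributions}
We show below that $V=\lim_{n\to\infty}n^{-1}\Var T_n$ exists. Put
\begin{equation}\label{defA}
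V_0=\frac{1-2\rho}{J^2},\qquad \sigma=\sqrt{V/V_0},\qquad A=A(r)=\frac13\Bigl(\frac{J^2}{1-2\rho}\Bigr)^{1/3}M(\sigma).
\end{equation}
The number $V_0$ is the analogue of $V$ for a bond of the homogeneous process in equilibrium at density $\rho$. Thus $\sigma$ compares the fluctuations of the flow through the slow bond with those of an equilibrium flow that carries the same current.

\begin{theorem}\label{thm:main}
For every $r\in(0,1)$, as $x\to+\infty$,
\[
\mu(\eta_x)=1-\mu(\eta_{1-x})=\rho+\bigl(A+o(1)\bigr)x^{-2/3}
\]
and
\[
\Cov_\mu(\eta_x,\eta_{x+1})=\bigl((1-2\rho)A+o(1)\bigr)x^{-2/3}.
\]
\end{theorem}

\begin{theorem}\label{thm:sign}
The amplitude $A$ has the sign of $\sigma-1$. It is strictly negative for $0<r\le1/6$, and the set $\{r:A(r)=0\}$ has no accumulation point in $(0,1)$.
\end{theorem}

Hence $\nu=1/2$ fails for every $r$, and $\nu=2/3$ for every $r$ outside a discrete subset of $(1/6,1)$. We expect that $\sigma<1$ for all $r$, so that this subset is empty, but we do not prove it.

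The next theorem describes the correlations that produce the tail. At distance $x$ they extend over a length of order $x^{2/3}$. Write
\[
N(x)=\eta_1+\dots+\eta_x,\qquad a_x=\Bigl(\frac{x}{J(1-2\rho)}\Bigr)^{1/3}.
\]

\begin{theorem}\label{thm:field}
For every $r\in(0,1)$, under $\mu$ and as processes in $y\in\R$,
\[
\frac{N(x+\lfloor 2Ja_x^2y\rfloor)-N(x)-2\rho Ja_x^2y}{Ja_x}\Longrightarrow \hh_\sigma(y)-\hh_\sigma(0)\qquad\text{as }x\to\infty .
\]
\end{theorem}

The proof of Theorem \ref{thm:main} has three steps, on which we now comment.

\smallskip
(1) The number $\mu(N(x))$ equals $J$ times the mean time that a particle takes to cross $[1,x]$. This is an expected Busemann function for last-passage percolation (LPP) with a reinforced diagonal. Along the diagonal the Busemann function has Brownian fluctuations, because geodesics are pinned there. Pinning and its consequences are due to \cite{BSiS,BSaS}. We give a short proof of the exponential estimate that we need.

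\smallskip
(2) Away from the diagonal, distance plays the role of time. The Brownian fluctuations act as initial data for homogeneous LPP, and this gives $\mu(N(x))-\rho x=(3A+o(1))x^{1/3}$. Such variational limits appear in \cite{CLW,CFS}. We derive ours from convergence to the directed landscape \cite{DV} and tightness of exit points, as in the proof of \cite[Theorem 2.3]{BuSS}. The resulting tail is a spatial counterpart of the Krug--Meakin correction \cite{KM} to the speed of a growing interface.

\smallskip
(3) It remains to differentiate this asymptotic relation in $x$. A distributional limit does not allow that, and we know of no monotonicity of the profile. We prove instead that the mean passage time is smooth on the KPZ scale. We truncate the boundary data at a level $R$ and continue a determinantal formula to complex numbers of rows and columns. The continuation is bounded by $\exp(CR^{18})$, while the truncation error decays faster than every power of $R$. Polynomial approximation turns these two bounds into bounds on derivatives.

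\subsection{Notation and conventions}
\begin{enumerate}
\item For $k\in\Z$ we write $\mb k=(k,k)$. The standard basis is $\mb e_1,\mb e_2$. Inequalities and floors of vectors are taken coordinatewise.
\item Positive constants $c,C$ may change from line to line. They may depend on $r$ and on other parameters that have been fixed, but not on $x$. The integer $x$ is always large when it serves as a scale.
\item The arrow $\Longrightarrow$ denotes convergence in distribution. For processes it refers to uniform convergence on compact sets.
\item A family of random variables is \emph{tame} if it is bounded in $L^p$ for every $p<\infty$, uniformly in $x$ and in the points and sets that index it.
\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:model} introduces the last-passage model, states the estimates that we need, and deduces Theorems \ref{thm:main} and \ref{thm:field}. Section \ref{sec:reg} proves the smoothness estimate. Section \ref{sec:details} proves the pinning and exit point bounds. Theorem \ref{thm:sign} is proved in Appendix \ref{sec:sign}.

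\section{The last-passage model and the limit theorems}\label{sec:model}

\subsection{Last-passage percolation and the directed landscape}
Let $\{Y_v\}_{v\in\Z^2}$ be independent exponential variables of mean $1$. Set $\omega_v=Y_v/r$ on the diagonal $\cD_0=\{\mb k:k\in\Z\}$ and $\omega_v=Y_v$ elsewhere. For $u\le v$, let $L(u,v)$ be the largest sum of the weights $Y$ along an up-right path from $u$ to $v$, \emph{omitting the first vertex}. Define $T(u,v)$ in the same way from $\omega$. Both equal $-\infty$ if $u\not\le v$. Both are superadditive, $L\le T$, and geodesics are almost surely unique.

Label the particles of the step configuration by $j=1,2,\dots$ from right to left. In the standard coupling (see \cite{BSaS}), particle $j$ jumps from $x$ to $x+1$ at time $\omega_{\mb 1}+T(\mb 1,(j+x,j))$. By \cite[Theorem 2]{BSiS} and the subadditive ergodic theorem,
\begin{equation}\label{lambda}
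n^{-1}T(\mb 0,\mb n)\to\lambda:=1/J>4\qquad\text{almost surely and in }L^1.
\end{equation}

For $z\in(0,1)$ define
\[
g(v)=(\sqrt{v_1}+\sqrt{v_2})^2,\qquad \ell_z(v)=\frac{v_1}{1-z}+\frac{v_2}{z},\qquad \xi_z=\bigl((1-z)^2,z^2\bigr).
\]
On the positive quadrant $g\le\ell_z$, with equality along $\xi_z$. Abbreviate $\ell=\ell_\rho$ and $\xi=\xi_\rho$, and put
\[
\beta=\frac{\rho^2}{1-2\rho},\qquad \kappa(v)=v_2-\beta(v_1-v_2),\qquad \bar L(u,v)=L(u,v)-\ell(v-u).
\]
The line through $v$ in direction $\xi$ meets the diagonal at $\kappa(v)\mb 1$. Direct calculation gives
\begin{equation}\label{ident}
\ell(\mb 1)=\lambda,\quad \ell(\xi)=1,\quad \kappa(\xi)=0,\quad \mb e_1=\frac{\xi}{1-2\rho}-\beta\mb 1,\quad \partial_z\ell_z\big|_{z=\rho}=-V_0\kappa .
\end{equation}

We use two known results about the homogeneous model.

\begin{lemma}[\cite{Jo1,LR}]\label{lem:tail}
For each $\ve>0$ there are $c,C$ such that, for $s\ge0$, $n\ge1$ and $v\ge\mb 1$ with $\ve\le v_1/v_2\le1/\ve$,
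\[
\Pp\bigl(|L(\mb 0,v)-g(v)|>s|v|^{1/3}\bigr)\le Ce^{-cs},\qquad \Pp\bigl(L(\mb 0,\mb n)\ge(4+\ve)n\bigr)\le Ce^{-cn}.
\]
\end{lemma}

Set
\[
b_x=2a_x^2/V_0,\qquad k_0=\lfloor-\beta x\rfloor,\qquad \mb p_x(y,s)=\Bigl\lfloor \frac{sx}{1-2\rho}\,\xi+(yb_x-\beta x)\mb 1\Bigr\rfloor .
\]
Then $\mb p_x(y,0)\in\cD_0$, $\mb p_x(0,0)=\mb k_0$ and $\mb p_x(0,1)=(x,0)$.

\begin{theorem}[\cite{DV}]\label{thm:DL}
As processes on $\{s<s'\}$,
\[
\Ll_x(y,s;y',s'):=a_x^{-1}\bar L\bigl(\mb p_x(y,s),\mb p_x(y',s')\bigr)\Longrightarrow\Ll(y,s;y',s').
\]
\end{theorem}

In \cite{DV} the space variable runs along $\mb e_1$. By \eqref{ident}, our coordinates differ from those by a reflection of space and by a displacement of order $x^{-1/3}$ in the scaled time variables. Neither affects the statement, since the convergence is locally uniform and $\Ll$ is continuous and invariant in law under reflection.

\subsection{The stationary passage time}
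The three results of this subsection are proved in Section \ref{sec:details}. For $n\ge1$ let
\[
\Delta_k^{(n)}=T(\mb k-\mb n,\mb k)-T(\mb k-\mb n,\mb k-\mb 1).
\]

\begin{proposition}\label{prop:H}
The limits $\Delta_k=\lim_n\Delta_k^{(n)}$ exist almost surely and form a stationary ergodic sequence of mean $\lambda$. Define $H(0)=0$, $H(k)-H(k-1)=\Delta_k$ and $\bar H(k)=H(k)-\lambda k$. Then the following hold for every $p<\infty$.
\begin{enumerate}
\item[(i)] $\|\Delta_k-\Delta_k^{(n)}\|_p\le C_pe^{-c_pn}$.
\item[(ii)] The limit $V$ exists and equals $\sum_k\Cov(\Delta_0,\Delta_k)$, and $n^{-1/2}\bar H(\lfloor n\,\cdot\,\rfloor)\Longrightarrow\sqrt V\,B$.
\item[(iii)] $\bigl\|\max_{|k|\le n}|\bar H(k)|\bigr\|_p\le C_p\sqrt n$.
\end{enumerate}
\end{proposition}

Extend $H$ from the diagonal to $\Z^2$ by
\begin{equation}\label{G}
G(v)=\sup_{k\in\Z}\{H(k)+L(\mb k,v)\},\qquad \bar G=G-\ell,\qquad X(v)=x^{-1/3}\bigl(\bar G(v)-\bar H(k_0)\bigr).
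\end{equation}
The function $G$ is nondecreasing in both coordinates. Superadditivity gives $H(j)-H(k)\ge T(\mb k,\mb j)\ge L(\mb k,\mb j)$, so $G(\mb j)=H(j)$. For $j\le v_2$, the difference $G(v)-H(j)$ depends only on the weights in rows at or below $v_2$. Finally, $G(v+\mb j)-H(j)$ is $G(v)$ evaluated in the environment shifted by $\mb j$.

To locate maximizers we use the pseudometric
\[
D(u,v)=\bigl(x^{-2/3}|\kappa(u-v)|\bigr)^{3/5}.
\]

\begin{lemma}\label{lem:exit}
Fix $K\ge1$. Let $\cB$ be a set of lattice points in $[-Kx,Kx]^2$ of diameter at most $Kx^{2/3}$. Let $\cD$ be either $\cD_0$ or a row $\Z\times\{j\}$ with $|j|\le Kx$. Then the following variables are tame:
\begin{align*}
\Theta&=\sup_{k\in\Z}\bigl\{x^{-1/3}|\bar H(k)-\bar H(k_0)|-\tfrac14D(\mb k,\mb k_0)\bigr\},\\
\Xi(\cD,\cB)&=\sup_{u\in\cD,\,v\in\cB}\bigl(x^{-1/3}\bar L(u,v)+D(u,v)\bigr)^+ .
\end{align*}
\end{lemma}

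By the triangle inequality, for $v\in\cB$ and $k\in\Z$,
\begin{equation}\label{key}
x^{-1/3}\bigl(\bar H(k)-\bar H(k_0)+\bar L(\mb k,v)\bigr)\le\Theta+\Xi(\cD_0,\cB)+\tfrac14D(\mb k_0,v)-\tfrac34D(\mb k,v).
\end{equation}
The supremum of the left side over $k$ is $X(v)$. Together with $G(v)\ge H(v_1\wedge v_2)$, this shows that the supremum in \eqref{G} is attained and that $G(v)$ is integrable. Since $\E\bar H(j)=0$, there is a function $\Psi$ on $\Z$ with
\[
\E\bar G(v)=\Psi(v_1-v_2).
\]
Moreover,
\begin{equation}\label{tameX}
X(v)\text{ is tame for }\quad x/2\le v_1-v_2\le2x,\quad |\kappa(v-\mb k_0)|\le2x^{2/3}.
\end{equation}
Indeed, \eqref{key} bounds $X(v)$ from above. From below, $X(v)\ge x^{-1/3}\bar L(\mb k_0,v)$. Lemma \ref{lem:tail} controls this variable, because $|(g-\ell)(v-\mb k_0)|\le Cx^{1/3}$ by Taylor expansion around the direction $\xi$.

For $s\in\R$ define
\[
\eta^G_x(s)=\sum_{j\in\Z}1\{G(j+x-1,j)\le s<G(j+x,j)\}.
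\]
Monotonicity of $G$ shows that $\eta^G_x(s)\in\{0,1\}$. We say that particle $j$ is at $x$ when the $j$th term equals $1$.

\begin{proposition}\label{prop:palm}
For every bounded measurable function $F$ and every site $x$,
\begin{align}
\mu(F)&=J\,\E\int_0^{\Delta_1}F(\eta^G(s))\,ds,\label{palm}\\
\mu(\eta_x)&=J\,\E[G(x,0)-G(x-1,0)]=\rho+J\bigl(\Psi(x)-\Psi(x-1)\bigr).\label{little}
\end{align}
\end{proposition}

\subsection{Convergence to the KPZ fixed point}

\begin{proposition}\label{prop:conv}
As processes in $\mb y\in\R^2$,
\[
a_x^{-1}\bigl(\bar G((x,0)+\lfloor b_x\mb y\rfloor)-\bar H(k_0)\bigr)\Longrightarrow\hh_\sigma(\kappa(\mb y)).
\]
Furthermore, $\Psi(x)/a_x\to M(\sigma)$.
\end{proposition}

\begin{proof}
Put $B_x(y)=a_x^{-1}(\bar H(\lfloor yb_x-\beta x\rfloor)-\bar H(k_0))$. Since $Vb_x/a_x^2=2\sigma^2$, Proposition \ref{prop:H}(ii) gives $B_x\Longrightarrow\sqrt2\,\sigma B$.

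The processes $B_x$ and $\Ll_x$ use some of the same weights, so we first show that they decouple. On a compact set, $B_x$ depends only on rows below $-\beta x+O(x^{2/3})$. On a compact set with $s\ge\ve$, the process $\Ll_x$ depends only on rows above $-(1-\ve)\beta x-O(x^{2/3})$. These sets of rows are disjoint for large $x$. In any joint subsequential limit, the limit of $B_x$ is therefore independent of the restriction of $\Ll$ to $s>0$. By continuity of $\Ll$, it is independent of $\Ll(\cdot,0;\cdot,1)$.

Let $\mb y$ range over a compact set, and let $\cB$ be the corresponding set of points $v=(x,0)+\lfloor b_x\mb y\rfloor$. Each of them equals $\mb p_x(\kappa(\mb y)+o(1),1+o(1))$, with uniform errors. If the supremum in \eqref{G} is restricted to $|k-k_0|\le Rb_x$, the joint convergence just proved gives the assertion with the supremum in \eqref{hM} restricted to $|y'|\le R$.

By Theorem \ref{thm:DL}, the lower bound $\min_{v\in\cB}x^{-1/3}\bar L(\mb k_0,v)$ for $\min_\cB X$ is tight. Then \eqref{key} shows that the restriction changes none of the values $G(v)$, $v\in\cB$, outside an event whose probability tends to $0$ as $x\to\infty$ and then $R\to\infty$. The same holds in \eqref{hM}, by the parabolic decay of $\Ll$ \cite[Corollary 10.7]{DOV}. This proves the first assertion. The second follows by taking $\mb y=\mb 0$ and using the uniform integrability supplied by \eqref{tameX}.
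\end{proof}

\subsection{Proofs of the limit theorems}
Write $\nabla\Psi(x)=\Psi(x+1)-\Psi(x)$. The following estimate is proved in Section \ref{sec:reg}.

\begin{proposition}\label{prop:reg}
There are $c,C$ such that, for large $x$ and $x\le x'\le(1+c)x$,
\[
|\nabla\Psi(x')-\nabla\Psi(x)|\le Cx^{-2/3}\Bigl(\frac{x'-x}{x}+x^{-1/3}\Bigr).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h=\lfloor\ve x\rfloor$ with $\ve$ small. Averaging Proposition \ref{prop:reg} over $x\le x'<x+h$ gives
\[
x^{2/3}\nabla\Psi(x)=x^{2/3}\,\frac{\Psi(x+h)-\Psi(x)}{h}+O(\ve+x^{-1/3}).
\]
By Proposition \ref{prop:conv}, $J\Psi(x)=(3A+o(1))x^{1/3}$. Letting $x\to\infty$ and then $\ve\to0$ yields $Jx^{2/3}\nabla\Psi(x)\to A$. Now \eqref{little} gives the asymptotics of $\mu(\eta_x)$. The identity $\mu(\eta_x)=1-\mu(\eta_{1-x})$ holds because the map $\eta_x\mapsto1-\eta_{1-x}$ preserves both the dynamics and the step configuration.

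By stationarity, $\mu(\eta_x(1-\eta_{x+1}))$ is constant in $x\ge1$. Its limit at infinity is $J$. Hence
\[
\Cov_\mu(\eta_x,\eta_{x+1})=\mu(\eta_x)\bigl(1-\mu(\eta_{x+1})\bigr)-\rho(1-\rho),
\]
and the second assertion follows from the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
By \eqref{palm}, we may take $\eta=\eta^G(s)$, where the environment has density $J\Delta_1$ with respect to $\Pp$ and $s$ is uniform on $[0,\Delta_1)$. At such a time, the particles at positive sites are those with labels $j\le0$. So for $x',n\ge1$ and $v=(x'+1-n,1-n)$,
\begin{equation}\label{invert}
N(x')\ge n\iff G(v)>s\iff n-1<\rho x'+J\bar G(v)-Js.
\end{equation}
Let $v_x(y)=(x,0)-\lfloor\rho x\rfloor\mb 1+\lfloor2Ja_x^2y\,(1-\rho,-\rho)\rfloor$, and note that $2Ja_x^2\,\kappa(1-\rho,-\rho)=-b_x$. Proposition \ref{prop:conv}, applied after a diagonal shift, shows that under $\Pp$
\begin{equation}\label{vx}
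a_x^{-1}\bigl(\bar G(v_x(y))-\bar G(v_x(0))\bigr)\Longrightarrow\hh_\sigma(-y)-\hh_\sigma(0).
\end{equation}
For $y$ in a compact set, the left side depends only on rows below $-\rho x/2$. It is thus independent of $\Delta_1^{(n)}$ for fixed $n$ and large $x$. By Proposition \ref{prop:H}(i), \eqref{vx} also holds under the weighted measure.

The remaining estimates hold in probability, uniformly for $y$ in a compact set. They pass to the weighted measure by absolute continuity. By Proposition \ref{prop:conv}, moving $v_x(y)$ by at most $x^{3/5}$ changes $\bar G$ by $o(a_x)$. With Proposition \ref{prop:H}(iii) we also have $\bar G(v_x(y))=O(\sqrt x)$. Apply \eqref{invert} with $x'=x+\lfloor2Ja_x^2y\rfloor$ and $n=\lfloor\rho x'+J\bar G(v_x(y))\pm\ve a_x\rfloor$. Then $|v-v_x(y)|=O(\sqrt x)$, and we obtain
\[
N(x')=\rho x'+J\bar G(v_x(y))+o(a_x).
\]
The theorem follows from \eqref{vx} and the reflection symmetry of the law of $\hh_\sigma$.
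\end{proof}

\section{Regularity of the mean passage time}\label{sec:reg}

In this section $\theta=1-\rho$. For $v_2>u_2$, write $L^\uparrow(u,v)=Y_{u+\mb e_2}+L(u+\mb e_2,v)$. This is the passage time over paths whose first step is vertical, so $L^\uparrow\le L$.

\subsection{A determinantal formula}
Let $n,m\ge1$ and $f_1\le\dots\le f_n<s$. Our starting point is the formula
\begin{equation}\label{joh}
F:=\Pp\Bigl(\max_{1\le k\le n}\{f_k+L^\uparrow((k,0),(n,m))\}\le s\Bigr)=\det\Bigl[\frac1{2\pi\ii}\oint\frac{z^{j-i-1}e^{z(f_i-s)}}{(1-z)^m}\,dz\Bigr]_{i,j=1}^n,
\end{equation}
where the contour surrounds $0$ and $1$. It is the exponential limit of a result of Johansson \cite{Jo2}. For geometric weights, he shows that the passage times $y_1\le\dots\le y_n$ in row $m$ have probability $\det[\nabla^{j-i}p_m(y_j-f_i)]$. Here $p_m$ is the law of a sum of $m$ weights and $\nabla$ is the forward difference. Summing successively over $y_n,\dots,y_1\le s$ gives $\det[\nabla^{j-i-1}p_m(s+1-f_i)]$. In the limit, $p_m$ becomes the Gamma density and $\nabla$ becomes a derivative. Laplace inversion and the substitution $z\mapsto-z$ give \eqref{joh}.

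Suppose that $f_k=f_W$ for $W\le k\le n$. For $\re w>\max(\re z,0)$ define
\begin{gather*}
\chi(z,w)=\sum_{k=1}^Wz^{k-1}\int_{\Omega_k}e^{wy_1-zy_k}\,dy_1\cdots dy_k,\\
\Omega_k=\{y_1<\dots<y_k<f_k,\ \ y_j\ge f_j\text{ for }j<k\}.
\end{gather*}
Encoding the initial data by a hitting problem is an idea of Matetski, Quastel and Remenik \cite{MQR}; see \cite{Rah} for LPP. Functions with the reproducing property \eqref{repro} below are used in \cite{Liu,LL}. We include the short derivation of the form that we need.

\begin{lemma}\label{lem:fred}
Let $\Gamma_0\subset\{\re z<\theta\}$ and $\Gamma_1\subset\{\re w>\theta\}$ be simple positively oriented contours around $0$ and $1$. With $\Phi(w)=w^n(1-w)^{-m}e^{-sw}$,
\begin{equation}\label{series}
F=\sum_{k\ge0}\frac1{k!}\oint_{\Gamma_1^k}\oint_{\Gamma_0^k}\det\Bigl[\frac1{w_i-z_j}\Bigr]_{i,j=1}^k\prod_{j=1}^k\frac{\Phi(w_j)}{\Phi(z_j)}\,\chi(z_j,w_j)\,\frac{dz_j\,dw_j}{(2\pi\ii)^2}.
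\end{equation}
\end{lemma}

\begin{proof}
Let $e_i(z)=z^{-i}e^{zf_i}$. For $\re w>0$ we have $e_i(w)=\int_{y_1<\dots<y_i<f_i}e^{wy_1}\,dy$. Split this integral according to the first $k$ with $y_k<f_k$. Then $(y_1,\dots,y_k)\in\Omega_k$, and $k\le W$ because $\Omega_k$ is empty for $k>W$. Since $y_k<f_k\le f_i$, the remaining variables contribute $(f_i-y_k)^{i-k}/(i-k)!$. This is the residue at $0$ of $e_i(z)z^{k-1}e^{-zy_k}$, and that residue vanishes for $k>i$. Hence
\begin{equation}\label{repro}
\frac1{2\pi\ii}\oint_{\Gamma_0}e_i(z)\chi(z,w)\,dz=e_i(w),\qquad 1\le i\le n,\quad w\in\Gamma_1.
\end{equation}

Let $\gamma(z)=(1-z)^{-m}e^{-sz}$. Write the matrix in \eqref{joh} as $\mathsf A^0+\mathsf A^1$, the integrals of $e_i(z)\gamma(z)z^{j-1}$ over $\Gamma_0$ and $\Gamma_1$. The matrix $\mathsf A^0$ is triangular with unit diagonal. Expand $\chi(z,w)/\gamma(z)=\sum_{k\ge1}q_k(w)z^{k-1}$ near $z=0$. By \eqref{repro}, $e_i=\sum_{k\le n}\mathsf A^0_{ik}q_k$. Therefore $\mathsf A^1=\mathsf A^0\mathsf Q$ and $F=\det(I+\mathsf Q)$, where
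\[
\mathsf Q_{kj}=\frac1{2\pi\ii}\oint_{\Gamma_1}q_k(w)\gamma(w)w^{j-1}\,dw .
\]
By cyclicity, $F$ is the Fredholm determinant $\det(I+\mathsf K)$ on $\Gamma_1$, with measure $dw/2\pi\ii$, of the finite rank kernel
\[
\mathsf K(w',w)=\gamma(w)\sum_{k=1}^n(w')^{k-1}q_k(w)=\frac{\gamma(w)}{2\pi\ii}\oint_{\Gamma_0}\frac{\chi(z,w)}{\gamma(z)}\,\frac{(w'/z)^n-1}{w'-z}\,dz .
\]
The part of the integrand that contains $-1$ is analytic inside $\Gamma_0$ and drops out. The Fredholm expansion is then \eqref{series}.
\end{proof}

\subsection{Continuation in the endpoint}

\begin{proposition}\label{prop:an}
There are $\delta\in(0,1/4)$ and $C$ with the following property. Let $x$ be large, $1\le R\le x^{1/4}$, $d=\lfloor Rx^{2/3}\rfloor$ and $S\in[-R,R]$. Let $f:\{-d,\dots,d\}\to\R$ be nondecreasing, with $|f(i)-i/\theta|\le Rx^{1/3}$. Then there is an analytic function $F_{f,S}(\tau,\zeta)$ on the polydisc $\{|\tau-1|<3\delta,\ |\zeta|<3\}$, measurable in $(f,S)$ and bounded by $\exp(CR^{18})$, such that
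\[
F_{f,S}(\tau,\zeta)=\Pp\Bigl(\max_{|i|\le d}\{f(i)+L^\uparrow(i\mb e_1,v)\}\le\ell(v)+Sx^{1/3}\Bigr)
\]
whenever $(\tau,\zeta)\in[1-\delta,1+\delta]\times[-1,1]$ and $v=\tau x\xi+\zeta x^{2/3}\mb 1$ is a lattice point.
\end{proposition}

\begin{proof}
Put $W=2d+1$ and $f_k=f((k-d-1)\wedge d)+(d+1)/\theta$. Put $(n,m)=v+(d+1)\mb e_1$ and $s=\ell(n,m)+Sx^{1/3}$. For large $x$ we have $n\ge W$, $m\ge1$ and $s>f_n$, and the probability in question is \eqref{series}. With principal branches,
\begin{equation}\label{logPhi}
\Phi(w)=\exp\bigl\{\tau x\,\phi(w)+\zeta x^{2/3}\psi(w)+(d+1)(\log w-w/\theta)-Sx^{1/3}w\bigr\},
\end{equation}
where
\[
\phi(w)=\theta^2\log w-(1-\theta)^2\log(1-w)-w,\qquad \psi(w)=\log w-\log(1-w)-\lambda w .
\]
We will fix the contours and \emph{define} $F_{f,S}$ for complex $(\tau,\zeta)$ by \eqref{series} and \eqref{logPhi}. Each term is entire in $(\tau,\zeta)$. The contours cross the branch cuts, which is harmless because they are not moved afterwards. It suffices to bound the terms uniformly.

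\smallskip
\emph{Step 1: the contours.} We have $\phi'(w)=(w-\theta)^2/(w(1-w))$. Along $w=\theta+te^{\ii\pi/4}$,
\[
\frac{d}{dt}\re\phi(w)=t^2\re\frac{e^{3\ii\pi/4}}{w(1-w)}.
\]
Here $\arg w\in[0,\pi/4)$ and $\arg(1-w)\in(-3\pi/4,0]$. So the fraction has argument in $(\pi/2,3\pi/2)$, and its real part is strictly negative for all $t\ge0$. On the segment joining $\theta+\Lambda(1\pm\ii)$ we have $\re\phi=-\Lambda+O(\log\Lambda)$. Fix a large $\Lambda$. By compactness,
\[
\re(\phi(w)-\phi(\theta))\le-c|w-\theta|^3
\]
on the boundary of the triangle with vertices $\theta$ and $\theta+\Lambda(1\pm\ii)$. Replacing $(w,\theta)$ by $(1-w,1-\theta)$ turns $\phi$ into $-\phi-1$. So likewise $\re(\phi(z)-\phi(\theta))\ge c|z-\theta|^3$ on the boundary of the triangle with vertices $\theta$ and $\theta-\Lambda(1\pm\ii)$. Let $\Gamma_1$ and $\Gamma_0$ be these two boundaries, translated by $x^{-1/3}$ and $-x^{-1/3}$ respectively.

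Write $w=\theta+x^{-1/3}U$ and $z=\theta+x^{-1/3}Z$, so that $\re U\ge1$ and $\re Z\le-1$. The translation changes $x\re\phi(w)$ by $O(|U|^2)$. On $\Gamma_1$ we also have $x|\phi(w)-\phi(\theta)|\le C|U|^3$. Both $\psi$ and $\log w-w/\theta$ have a critical point at $\theta$, so they differ from their values there by $O(|w-\theta|^2)$. The same estimates hold on $\Gamma_0$. If $\delta$ is small, it follows that throughout the polydisc
\begin{equation}\label{Phibd}
|\Phi(w)/\Phi(z)|\le\exp\bigl\{-c(|U|^3+|Z|^3)+CR(|U|^2+|Z|^2)\bigr\}.
\end{equation}

\smallskip
\emph{Step 2: the initial data.} We claim that
\begin{equation}\label{chibd}
|\chi(z,w)|\le x^{1/3}\exp\{CR(|U|^2+|Z|^2)\}.
\end{equation}
The term $k=1$ of $\chi$ equals $e^{(w-z)f_1}/(w-z)$ and obeys this bound. For $k\ge2$, factor the integrand as
\[
e^{(w-\theta)y_1}\cdot(z/\theta)^{k-1}e^{-(z-\theta)y_k}\cdot\theta^{k-1}e^{-\theta(y_k-y_1)} .
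\]
On $\Omega_k$ we have $y_1\ge-Rx^{1/3}$ and $f_{k-1}<y_k<f_k$. Hence $|y_k-(k-1)/\theta|\le CRx^{1/3}$. For complex $q$, the inequality $|q|^2\le e^{|q|^2-1}$ gives $|qe^{1-q}|\le e^{|q-1|^2/2}$. Take $q=z/\theta$ and use $k\le W\le3Rx^{2/3}$. This bounds the middle factor by $e^{CR|Z|^2}$.

The last factor is the density of $(y_2,\dots,y_k)$ for a random walk that starts at $y_1$ and has exponential steps of rate $\theta$. Integrate it over $\Omega_k$ with $y_1=x^{1/3}y$ fixed, and sum over $k$. The result is the probability that the walk first falls below $(f_k)$ at a time in $[2,W]$. On this event the centered walk drops by at least $(y-3R)x^{1/3}$. A step $\mathsf e$ of the walk satisfies $\E e^{-a(\mathsf e-1/\theta)}\le e^{a^2/(2\theta^2)}$ for $a\ge0$. By Doob's inequality, the probability is at most $\exp\{-c((y-3R)^+)^2/R\}$. Finally,
\[
\int_{-R}^\infty\exp\bigl\{|U||y|-c((y-3R)^+)^2/R\bigr\}\,dy\le e^{CR|U|^2},
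\]
which proves \eqref{chibd}.

\smallskip
\emph{Step 3: the series.} In the variables $U,Z$ all powers of $x$ in \eqref{series} cancel. By \eqref{Phibd} and \eqref{chibd}, each factor in the product is at most $\exp\{CR^3-2c_1(|U_j|^3+|Z_j|^3)\}$ for some $c_1>0$.

Hadamard's inequality for the determinant would give only a doubly exponential bound in $R$, so we use its Cauchy structure. Since $(U-Z)^{-1}=\int_0^\infty e^{-tU}e^{tZ}\,dt$, the Cauchy--Schwarz inequality for Gram determinants gives
\[
\Bigl|\det\Bigl[\frac1{U_i-Z_j}\Bigr]\Bigr|^2\le\det\Bigl[\frac1{U_i+\overline{U_j}}\Bigr]\det\Bigl[\frac{-1}{Z_i+\overline{Z_j}}\Bigr].
\]
The second determinant on the right is at most the product of its diagonal entries, and so at most $1$. With $U_*=\max_j|U_j|$, Cauchy's formula shows that the first equals
\[
\prod_i\frac1{2\re U_i}\prod_{i<j}\Bigl(1-\frac{4\re U_i\re U_j}{|U_i+\overline{U_j}|^2}\Bigr)\le\exp\Bigl\{-\frac{k(k-1)}{2U_*^2}\Bigr\}.
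\]
For every value of $U_*$ we have $k(k-1)/(4U_*^2)+c_1U_*^3\ge c(k-1)^{6/5}$. The remaining factors $e^{-c_1|U_j|^3}$ and $e^{-c_1|Z_j|^3}$ have bounded integrals over the scaled contours. So for $k\ge1$ the $k$th term of \eqref{series} is at most $\exp\{CR^3k-c(k-1)^{6/5}\}$. The sum of these bounds is at most $\exp(CR^{18})$.
\end{proof}

\subsection{Truncation and polynomial approximation}
Let $o=(x,0)-\lfloor x\xi\rfloor$, and let $\cD$ be the row through $o$. Since $\beta>\rho^2$, we have $o_2-k_0\ge cx$. Let $\mathcal R=[1-\delta,1+\delta]\times[-1,1]$, and let $\cP$ be the set of lattice points
\[
v=o+\tau x\xi+\zeta x^{2/3}\mb 1,\qquad(\tau,\zeta)\in\mathcal R .
\]
We identify $v$ with its coordinates $(\tau,\zeta)$. Then $\cP$ is $Cx^{-2/3}$-dense in $\mathcal R$, and \eqref{tameX} applies to every $v\in\cP$.

For $1\le R\le x^{1/4}$ and $|i|\le d=\lfloor Rx^{2/3}\rfloor$, let $f^R(i)$ be the point of $[i/\theta-Rx^{1/3},\,i/\theta+Rx^{1/3}]$ closest to
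\[
G(o+i\mb e_1)-\ell(o)-\bar H(k_0)=i/\theta+x^{1/3}X(o+i\mb e_1).
\]
The function $f^R$ is nondecreasing and is independent of the weights above $\cD$. Define
\[
X^R(v)=x^{-1/3}\Bigl(\max_{|i|\le d}\{f^R(i)+L^\uparrow(o+i\mb e_1,v)\}-\ell(v-o)\Bigr).
\]

\begin{lemma}\label{lem:trunc}
For every $p$, $\Pp(X^R(v)\ne X(v))\le C_pR^{-p}$, uniformly in $v\in\cP$ and $1\le R\le x^{1/4}$.
\end{lemma}

\begin{proof}
We may assume that $R$ exceeds a large constant. Fix $K$ so that $[-Kx,Kx]^2$ contains $\cP$, $2\mb k_0$ and the points $o\pm d\mb e_1$. Put
\[
\Theta'=\sup_{w\in\cD\cap[-Kx,Kx]^2}\bigl(X(w)-\tfrac12D(\mb k_0,w)\bigr)^+ .
\]
Cut this part of $\cD$ into intervals $\cB_q$ on which $w_1-o_1\in[q,q+1)x^{2/3}$. By \eqref{key},
\[
\Theta'\le\Theta+C+\sup_q\bigl(\Xi(\cD_0,\cB_q)-c|q|^{3/5}\bigr)^+ .
\]
So $\Theta'$ is tame, by a union bound. Consequently, with probability at least $1-C_pR^{-p}$, each of
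\[
\Theta,\quad\Theta',\quad\Xi(\cD_0,\{v\}),\quad\Xi(\cD,\{v\}),\quad|X(v)|
\]
is at most $\sqrt R$. We work on this event. Note that the $D$-distances between $\mb k_0$, $o$ and $v$ are bounded.

By \eqref{key}, a maximizer $k$ for $G(v)$ satisfies $|k-k_0|\le CR^{5/6}x^{2/3}=o(x)$. In particular $k<o_2$. Let $w$ be the last point in $\cD$ of the $L$-geodesic from $\mb k$ to $v$. Then $G(v)\le G(w)+L^\uparrow(w,v)$. Superadditivity gives the reverse inequality for every point of $\cD$ in place of $w$. So $w$ maximizes $G(\cdot)+L^\uparrow(\cdot,v)$ over $\cD$, with value $G(v)$. It follows that
\[
-\sqrt R\le X(v)\le X(w)+x^{-1/3}\bar L(w,v)\le2\sqrt R+C-\tfrac12D(w,o).
\]
Hence $|w-o|\le CR^{5/6}x^{2/3}\le d$, and restricting to $|i|\le d$ loses nothing.

For $|i|\le d$ we have $X(o+i\mb e_1)\le\sqrt R+CR^{3/5}<R$, so the truncation lowers no value. A value that it raises contributes at most $-R+\sqrt R<X(v)$ to $X^R(v)$. Therefore $X^R(v)=X(v)$.
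\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
Condition on $f^R$ and apply Proposition \ref{prop:an}. For $v\in\cP$,
\[
\E\bigl[(-R)\vee X^R(v)\wedge R\bigr]=R-\int_{-R}^R\E F_{f^R,S}(\tau,\zeta)\,dS .
\]
By Lemma \ref{lem:trunc} and \eqref{tameX}, the left side is within $C_pR^{-p}$ of $\E X(v)=x^{-1/3}\Psi(v_1-v_2)$. The right side is analytic on the polydisc and bounded there by $\exp(CR^{18})$. By Cauchy's estimates, its Taylor polynomial $P_R$ at $(1,0)$, of a suitable degree at most $CR^{18}$, approximates it within $e^{-R}$ on $\mathcal R$. Taking $p=200$, we obtain
\begin{equation}\label{approx}
|P_R(v)-x^{-1/3}\Psi(v_1-v_2)|\le CR^{-200},\qquad v\in\cP.
\end{equation}

Markov's inequality for polynomials, applied in each variable, gives
\[
\sup_{\mathcal R}\bigl(|\partial_\tau Q|+|\partial_\zeta Q|\bigr)\le C(\deg Q)^2\sup_{\mathcal R}|Q|.
\]
Since $\cP$ is $Cx^{-2/3}$-dense, it follows that $\sup_{\mathcal R}|Q|\le2\max_\cP|Q|$ when $\deg Q\le Cx^{3/10}$ and $x$ is large. For $2R\le x^{1/60}$ this applies to $Q=P_{2R}-P_R$. Using \eqref{approx}, and Markov's inequality twice more,
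\[
\|P_{2R}-P_R\|_{C^2(\mathcal R)}\le CR^{72-200}.
\]
Similarly $\|P_1\|_{C^2(\mathcal R)}\le C$. Let $P=P_R$, where $R$ is the largest power of $2$ not exceeding $x^{1/60}$. Summing over powers of $2$ gives
\begin{equation}\label{P}
\|P\|_{C^2(\mathcal R)}\le C,\qquad|P(v)-x^{-1/3}\Psi(v_1-v_2)|\le Cx^{-3}\quad(v\in\cP).
\end{equation}

For $x\le x'\le(1+c)x$, choose $v\in\cP$ with $v_1-v_2=x'$ and $|\zeta|\le x^{-2/3}$. If $c$ is small, then $v+\mb 1$ and $v+\mb e_1$ also lie in $\cP$. The step $\mb 1$ increases $\zeta$ by $x^{-2/3}$ and leaves $\tau$ and $v_1-v_2$ unchanged. By \eqref{P} and Taylor's formula, $\partial_\zeta P(v)=O(x^{-2/3})$. By \eqref{ident}, the step $\mb e_1$ changes $\tau$ by $1/((1-2\rho)x)$ and $\zeta$ by $-\beta x^{-2/3}$. Taylor's formula now gives
\[
x^{-1/3}\nabla\Psi(x')=\frac{\partial_\tau P(v)}{(1-2\rho)x}+O(x^{-4/3}).
\]
The points chosen for $x$ and $x'$ are within distance $C((x'-x)/x+x^{-2/3})$ in $\mathcal R$, and $\partial_\tau P$ is Lipschitz by \eqref{P}. The proposition follows.
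\end{proof}

\section{Details of the pinning and exit point bounds}\label{sec:details}

This section uses only \eqref{lambda} and Lemma \ref{lem:tail}.

\subsection{Cut points on the diagonal}
For $j\ge i+2$, call $[i,j]$ an \emph{arc} if the $T$-geodesic from $\mb i$ to $\mb j$ meets the diagonal only at its ends. This event depends only on the weights in $[i,j]^2$. The arc \emph{covers} $k$ if $i<k<j$. Call $k$ a \emph{cut point} if no arc covers it. Subpaths of geodesics are geodesics, so for a cut point $k$,
\begin{equation}\label{cut}
T(\mb i,\mb j)=T(\mb i,\mb k)+T(\mb k,\mb j)\qquad\text{for all }i\le k\le j.
\end{equation}

\begin{lemma}\label{lem:cut}
The probability that $[1,n]$ contains no cut point is at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
Fix $\lambda'\in(4,\lambda)$. If $[0,n]$ is an arc, then
\[
T(\mb 0,\mb n-\mb 1)\le T(\mb 0,\mb n)-\omega_{\mb n}\le L(\mb 0,\mb n).
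\]
By \eqref{lambda}, choose $l$ with $\E T(\mb 0,\mb l)>\lambda'l$. The left side dominates a sum of $\lfloor(n-1)/l\rfloor$ independent copies of $T(\mb 0,\mb l)\ge0$. It therefore exceeds $\lambda'n$ outside an event of exponentially small probability. With Lemma \ref{lem:tail}, this gives constants $c_2,C_2$ such that
\begin{equation}\label{arc}
\Pp([0,n]\text{ is an arc})\le C_2e^{-2c_2n}.
\end{equation}

Thus almost surely only finitely many arcs cover $0$. Increasing $\omega_{\mb 0}$ creates no new arc that covers $0$, and it eventually destroys each existing one. So, after a large enough constant is added to $\omega_{\mb 0}$, the origin is a cut point with positive probability. The modified environment is absolutely continuous with respect to the original one. Hence $p_0:=\Pp(0\text{ is a cut point})>0$.

Choose $K$ so that $3\sum_{l>K}C_2e^{-c_2l}\le c_2p_0/12$. Call $k$ \emph{free} if no arc of length at most $K$ covers it. These events have probability at least $p_0$ and have finite range of dependence. Outside an event of probability $Ce^{-cn}$, the interval $[1,n]$ therefore contains at least $p_0n/2$ free points. By \eqref{arc}, we may also assume that every arc that covers a point of $[1,n]$ lies in $[-n,2n]$.

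If none of these free points is a cut point, they are all covered by arcs longer than $K$. The Vitali covering lemma gives a disjoint family of such arcs in $[-n,2n]$, of total length at least $p_0n/6$. Disjoint intervals are arcs independently. Summing over all families and using \eqref{arc}, the probability of this event is at most
\[
e^{-c_2p_0n/6}\prod_{I\subset[-n,2n],\ |I|>K}\bigl(1+C_2e^{-c_2|I|}\bigr)\le e^{-c_2p_0n/12},
\]
where $I$ runs over intervals with integer endpoints.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H}]
If $q\in[k-n,k-1]$ is a cut point, then \eqref{cut} gives $\Delta_k^{(n')}=T(\mb q,\mb k)-T(\mb q,\mb k-\mb 1)$ for all $n'\ge n$. Also $\Delta_k^{(n)}$ lies between $0$ and the sum of the weights in $[k-n,k]^2$. Lemma \ref{lem:cut} and the Cauchy--Schwarz inequality give $\|\Delta_k^{(n+1)}-\Delta_k^{(n)}\|_p\le C_pe^{-c_pn}$. This proves the existence of $\Delta_k$ and (i). Stationarity and ergodicity are inherited from the diagonal shift of the weights.

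Since $T(\mb 0,\mb n)=\sum_{k=1}^n\Delta_k^{(k)}$, part (i) gives
\begin{equation}\label{TH}
\|T(\mb 0,\mb n)-H(n)\|_2\le C.
\end{equation}
In particular $\E\Delta_k=\lambda$.

Let $\mathcal F_k$ be generated by the weights at sites $v\le\mb k$. Then $\Delta_k$ is $\mathcal F_k$-measurable, and $\Delta_k^{(n)}$ is independent of $\mathcal F_{k-n}$. By (i), the series $\vartheta_k=\sum_{n\ge1}\E[\Delta_{k+n}-\lambda\mid\mathcal F_k]$ converges in every $L^p$. The variables $\Delta_k-\lambda+\vartheta_k-\vartheta_{k-1}$ are stationary ergodic martingale differences; this is Gordin's decomposition \cite{Gor}. Moreover $\|\max_{|k|\le n}|\vartheta_k|\|_p\le C_pn^{1/p}$ for every $p$. The martingale invariance principle and the inequalities of Burkholder and Doob now give the convergence in (ii) and the bound (iii). The limiting variance is $\lim n^{-1}\Var H(n)=\sum_k\Cov(\Delta_0,\Delta_k)$. By \eqref{TH} it equals $\lim n^{-1}\Var T_n$.
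\end{proof}

\subsection{Exit point bounds}
The next lemma uses the familiar device of extending paths to two fixed outer points; compare \cite{BSiS}.

\begin{lemma}\label{lem:block}
Let $z\in[\rho/2,1/2]$ and let $n$ be large. Let $\cA,\cB\subset\Z^2$ have diameters at most $n^{2/3}$, and let $\cA\cup\cB$ have diameter at most $n$. Then, for $s\ge0$,
\[
\Pp\Bigl(\max_{u\in\cA,\,v\in\cB}\{L(u,v)-\ell_z(v-u)\}>sn^{1/3}\Bigr)\le Ce^{-cs}.
\]
\end{lemma}

\begin{proof}
Write $L_z(u,v)=n^{-1/3}(L(u,v)-\ell_z(v-u))$. Choose a point of $\cA$ and subtract $\lfloor Kn\xi_z\rfloor$ to obtain $u_-$. Choose a point of $\cB$ and add the same vector to obtain $v_+$. Take the constant $K$ so large that both coordinates of $v_+-u_-$ are at least $n$. For $u\in\cA$, Taylor expansion gives $|(g-\ell_z)(u-u_-)|\le Cn^{1/3}$. By Lemma \ref{lem:tail} there is $C_1$ with $\Pp(L_z(u_-,u)\ge-C_1)\ge1/2$. The same holds for $L_z(v,v_+)$ with $v\in\cB$.

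List $\cA$ in decreasing order of $u_1+u_2$. The event that $u$ is the first point with $\max_vL_z(u,v)>s$ depends only on sites whose coordinate sum exceeds $u_1+u_2$. It is therefore independent of $L_z(u_-,u)$. Superadditivity gives the first inequality in
\[
\Pp\bigl(\max_{u,v}L_z(u,v)>s\bigr)\le2\,\Pp\bigl(\max_vL_z(u_-,v)>s-C_1\bigr)\le4\,\Pp\bigl(L_z(u_-,v_+)>s-2C_1\bigr).
\]
The second follows in the same way, with $\cB$ listed in increasing order of $v_1+v_2$. Since $g\le\ell_z$, Lemma \ref{lem:tail} bounds the last probability.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exit}]
For $j\ge0$, let $Q_j$ be the maximum of $x^{-1/3}|\bar H(k)-\bar H(k_0)|$ over $|k-k_0|\le2^jx^{2/3}$. Then $\Theta\le Q_0+\sup_{j\ge1}(Q_j-c2^{3j/5})^+$. By Proposition \ref{prop:H}(iii),
\[
\E\bigl[((Q_j-c2^{3j/5})^+)^p\bigr]\le(c2^{3j/5})^{-6p}\,\E Q_j^{7p}\le C_p2^{-jp/10}.
\]
So $\Theta$ is tame.

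For $\Xi$, fix $v^*\in\cB$. For $q\in\Z$ let $\cA_q=\{u\in\cD:\kappa(v^*-u)\in[q,q+1)x^{2/3}\}$. The linear function $\kappa$ is not constant along $\cD$, so $\cA_q$ has diameter at most $Cx^{2/3}$. Apply Lemma \ref{lem:block} to $\cA_q$ and $\cB$ with
\[
n=C(1+|q|)x,\qquad z=\rho+\operatorname{sgn}(q)\,n^{-1/3}.
\]
By \eqref{ident}, for $u\in\cA_q$ and $v\in\cB$,
\[
(\ell_z-\ell)(v-u)=-(z-\rho)V_0\,\kappa(v-u)+O(n^{1/3})\le x^{1/3}\bigl(-c|q|^{2/3}+C(1+|q|)^{1/3}\bigr).
\]
Also $D(u,v)\le C(1+|q|)^{3/5}$. Since $2/3>3/5$, a union bound gives
\[
\Pp\bigl(\Xi(\cD,\cB)>s\bigr)\le\sum_{q\in\Z}C\exp\Bigl\{-c\,\frac{s+|q|^{2/3}}{(1+|q|)^{1/3}}\Bigr\}\le Ce^{-c\sqrt s}.\qedhere
\]
\end{proof}

\subsection{Identification of the stationary measure}

\begin{proof}[Proof of Proposition \ref{prop:palm}]
Splitting a geodesic at its last diagonal vertex, and using $L\le T$, gives
\begin{equation}\label{last}
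T(\mb 1,v)=\max_{k\ge1}\{T(\mb 1,\mb k)+L(\mb k,v)\}.
\end{equation}
Let $q\ge1$ be a cut point. By \eqref{cut}, $T(\mb 1,\mb k)-H(k)$ takes the same value for all $k\ge q$.

Fix a site $x$ and $\lambda'\in(4,\lambda)$, and let $v=(j+x,j)$ with $j\to\infty$. By the ergodic theorem, $H(k)-\lambda'k$ is bounded above over $k<q$. By Lemma \ref{lem:tail} and the Borel--Cantelli lemma, $L(\mb k,\mb n)-\lambda'(n-k)$ is bounded above over $k\le q\le n$. So the terms with $k<q$ in \eqref{G} and \eqref{last} are at most $\lambda'j+O(1)$. In both formulas the term $k=j-|x|$ is at least $\lambda j+o(j)$. Hence there is a random constant $s_0$, not depending on $x$, such that
\[
\omega_{\mb 1}+T(\mb 1,(j+x,j))=s_0+G(j+x,j)\qquad\text{for all large }j.
\]
On any finite set of sites, the process started from the step configuration therefore agrees at time $s_0+s$ with $\eta^G(s)$, for all large $s$.

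For a local function $F$, the variables $\int_{H(j)}^{H(j+1)}F(\eta^G(s))\,ds$ are stationary and ergodic, and $H(j)/j\to1/J$. So the time average of $F$ along the process converges almost surely to the right side of \eqref{palm}. Its expectation converges to $\mu(F)$, because the law of the process converges to $\mu$. This proves \eqref{palm} for local $F$. Both sides define probability measures, so it holds in general.

During $[G(x,0),G(n+x,n))$, site $x$ is occupied for a total time $\sum_{j=1}^n(G(j+x,j)-G(j+x-1,j))$. The length of this interval is $\lambda n+o(n)$. The same argument therefore gives the first equality in \eqref{little}. The second holds because $J\ell(\mb e_1)=\rho$.
\end{proof}

\appendix
\section{The sign of the amplitude}\label{sec:sign}

\begin{lemma}\label{lem:M}
$M(\sigma)$ has the sign of $\sigma-1$.
\end{lemma}

\begin{proof}
The function $M$ is convex, being the expectation of a supremum of affine functions, and $M(1)=0$. Condition on $\Ll$, and let $y^*$ maximize $\Ll(\cdot,0;0,1)$. Then $\hh_1(0)\ge\hh_0(0)+\sqrt2B(y^*)$. The inequality is strict when $B(y^*+1)-B(y^*)$ is large enough, which has positive conditional probability. Hence $M(0)<M(1)=0$. Convexity gives $M(\sigma)\le(1-\sigma)M(0)<0$ for $\sigma<1$, and $M(\sigma)\ge(1-\sigma)M(0)>0$ for $\sigma>1$.
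\end{proof}

Since $(1-2\rho)^2=1-4/\lambda$, we have $V_0^2=\lambda^3(\lambda-4)$.

\begin{lemma}\label{lem:small}
If $r\le1/6$, then $V<V_0$.
\end{lemma}

\begin{proof}
Put $b=1/r$. Fix $v\ne\mb 0$ in $[0,n]^2$ and condition on all weights except $\omega_v$. Then $T(\mb 0,\mb n)$ equals a constant plus $(\omega_v-t)^+$, for some $t\ge0$. Its conditional variance is $(\E\omega_v)^2q_v(2-q_v)$, where $q_v$ is the conditional probability that the geodesic visits $v$.

The geodesic has $2n$ vertices after its first. Let $qn$ be the expected number of these on the diagonal. Apply the Efron--Stein inequality, using concavity for the $n$ diagonal sites and $q_v(2-q_v)\le2q_v$ for the others. This gives
\[
n^{-1}\Var T(\mb 0,\mb n)\le b^2q(2-q)+2(2-q)=b^2(2-q)(q+2b^{-2})\le(b+b^{-1})^2.
\]
On the other hand, $\lambda\ge\E T(\mb 0,\mb 1)=b+3/2$. For $b\ge6$ we conclude that
\[
V_0^2-V^2\ge(b+\tfrac32)^3(b-\tfrac52)-(b+b^{-1})^4\ge2b^3-\tfrac{17}2b^2-\tfrac{27}2b-15>0.\qedhere
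\]
\end{proof}

\begin{lemma}\label{lem:analytic}
The functions $\lambda$ and $V$ are real analytic in $r\in(0,1)$.
\end{lemma}

\begin{proof}
Let $d_{k,n}=\Delta_k^{(n)}-\Delta_k^{(n-1)}$, with $\Delta_k^{(0)}=0$. This is a function of the weights $\omega$ in $[k-n,k]^2$, and the function itself does not depend on $r$. By Proposition \ref{prop:H}, for every $r\in(0,1)$,
\begin{equation}\label{sums}
\lambda=\sum_{n\ge1}\E_r\,d_{0,n},\qquad V=\sum_{n,n'\ge1}\ \sum_{|k|\le n+n'}\bigl(\E_r[d_{0,n}d_{k,n'}]-\E_r\,d_{0,n}\,\E_r\,d_{k,n'}\bigr).
\end{equation}
Fix $r_0\in(0,1)$. Suppose that $F\in L^2(\Pp_{r_0})$ depends on the diagonal only through the weights indexed by a finite set $I$. For complex $z$ near $r_0$, set
\[
\E_zF=\E_{r_0}\Bigl[F\prod_{k\in I}\frac z{r_0}e^{-(z-r_0)\omega_{\mb k}}\Bigr].
\]
This is analytic in $z$ and agrees with $\E_rF$ at real $z=r$. By the Cauchy--Schwarz inequality,
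\[
|\E_zF|\le\alpha(z)^{|I|}\,\|F\|_{L^2(\Pp_{r_0})},\qquad\alpha(z)^2=\frac{|z|^2}{r_0(2\re z-r_0)}.
\]
By Proposition \ref{prop:H}(i) at $r_0$, the terms of the two series in \eqref{sums} are bounded by $C(\alpha(z)^Ce^{-c})^n$ and $C(\alpha(z)^Ce^{-c})^{n+n'}$. Since $\alpha(z)\to1$ as $z\to r_0$, both series converge uniformly in a complex neighborhood of $r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
By \eqref{defA} and Lemma \ref{lem:M}, $A$ has the sign of $\sigma-1$, which is the sign of $V^2-\lambda^3(\lambda-4)$. This function of $r$ is real analytic on $(0,1)$ by Lemma \ref{lem:analytic}, and it is negative on $(0,1/6]$ by Lemma \ref{lem:small}. Its zeros therefore cannot accumulate in $(0,1)$.
\end{proof}

\end{document}
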